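\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}

\title[Equilibrium states for Sinai billiard flows]{Uniqueness of equilibrium states for all H\"older potentials of finite horizon Sinai billiard flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37C83, 37D35, 37D25}
\thanks{{\it Keywords}: Sinai billiards, Equilibrium states, Phase transitions}

\begin{document}

\begin{abstract}
We prove that every H\"older potential of a planar Sinai billiard flow with finite horizon has exactly one equilibrium state. This measure has positive entropy and full support. No condition is imposed on the recurrence to grazing collisions or on the size of the potential. Our second result gives the same conclusion for the collision map and every piecewise H\"older potential whose pressure exceeds its maximal Birkhoff average. The main tool is a version of Katok's lemma over a common base which holds for all ergodic measures of positive entropy, adapted or not. It allows typical orbit segments of two measures to be concatenated freely, at a bounded cost and with no change in their itineraries.
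\end{abstract}

\maketitle

\section{Introduction}
Let $\Phi$ be a continuous flow on a compact metric space and let $\psi$ be a potential. The pressure of $\psi$ is
\[
P(\psi):=\sup_\mu\left\{h(\mu)+\int\psi\,d\mu\right\},
\]
where $\mu$ ranges over the invariant Borel probability measures and $h(\mu)$ is the entropy of the time-one map. A measure attaining the supremum is called an equilibrium state. For a transitive Anosov flow, every H\"older potential has exactly one equilibrium state \cite{BowenRuelle}. The same is true for expansive flows with specification and sufficiently regular potentials \cite{Bowen,Franco}. In the language of statistical mechanics, these systems have no first order phase transitions.

The Sinai billiard flow, or periodic Lorentz gas, is uniformly hyperbolic, but grazing collisions make it non-differentiable and make its collision map discontinuous. Its smooth invariant measure is well understood \cite{CM}. The study of other equilibrium states is recent, and is surveyed by Demers and Liverani \cite{DL}.

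Baladi and Demers \cite{BD} constructed a unique measure of maximal entropy for the collision map under a sparse recurrence condition, and treated geometric potentials in \cite{BD2}. Lima, Obata and Poletti \cite{LOP} proved uniqueness among adapted measures, that is, those for which the logarithm of the distance to the singularities is integrable. Climenhaga and Day \cite{CD} then showed that the collision map of every finite horizon table has a unique measure of maximal entropy. For the flow, Baladi, Carrand and Demers \cite{BCD} proved uniqueness for $\psi=0$ under a sparse recurrence condition.

General H\"older potentials were studied by Carrand \cite{Carrand}. For a piecewise H\"older potential $g$ of the collision map, with pressure $P_*(g)$, he proved uniqueness provided that
\begin{equation}\label{eq Carrand}
P_*(g)-\sup g>s_0\log2\quad\text{and}\quad \sup g-\inf g<\log\Lambda .
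\end{equation}
Here $s_0$ bounds the frequency of nearly grazing collisions and $\Lambda$ is the minimal expansion rate. The second inequality may be replaced by a condition of small singular pressure. He also proved existence when $P_*(g)>\sup g$ \cite{Carrand2}. These results leave open whether the theorem of Bowen and Ruelle holds for Sinai billiard flows. To our knowledge, this was not known for any table.

In this paper we show that it holds for every table with finite horizon. Our starting point is an idea of Arima \cite{Arima}. For interval maps, he arranged the horseshoes of Katok's lemma \cite{Katok} over a single neighborhood of a periodic point, so that branches coming from different measures can be concatenated. We construct such a common base for billiards. The new feature is that no use is made of Pesin theory for the measures involved, so that non-adapted measures are included.

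\subsection{Main results}
Let $O_1,\dots,O_d\subset\mathbb T^2$ be pairwise disjoint closed convex scatterers with $C^3$ boundaries of positive curvature, and let $Q$ be the closure of their complement. We assume finite horizon in the sense of \cite{BD}: every trajectory has a non-tangential collision. The billiard flow $\Phi$ is continuous on the compact space $\Omega$ obtained from $Q\times S^1$ by identifying incoming and outgoing vectors. By a H\"older potential we mean a H\"older function on $Q\times S^1$. It need not respect the identification, because invariant measures give no mass to the set of collisions.

\begin{thm}\label{thm main}
Let $\Phi$ be a Sinai billiard flow with finite horizon. Then every H\"older potential has exactly one equilibrium state. This measure is ergodic, has positive entropy and has full support.
\end{thm}

\begin{cor}\label{cor main}
Let $\psi_0$ and $\psi$ be H\"older potentials. Then $q\mapsto P(\psi_0+q\psi)$ is $C^1$ on $\mathbb R$. Moreover, let $\alpha$ be an interior point of the set of averages of $\psi$ over invariant measures. Then
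\[
\sup\left\{h(\mu):\int\psi\,d\mu=\alpha\right\}=\min_{q\in\mathbb R}\{P(q\psi)-q\alpha\},
\]
and the supremum is attained by exactly one measure, which is ergodic and has full support.
\end{cor}

Let $M:=\partial Q\times[-\pi/2,\pi/2]$, with coordinates $(r,\varphi)$. Let $T:M\to M$ be the collision map and $\tau$ the free flight time. Tangencies count as collisions. We set
\[
\cS_0:=\{|\varphi|=\pi/2\},\qquad \cS_{\pm n}:=\bigcup_{i=0}^nT^{\mp i}\cS_0 .
\]
A point is \emph{regular} if its orbit avoids $\cS_0$. Let $\cA$ be the finite set of components of $M\setminus\cS_1$. The \emph{itinerary} $a(x)\in\cA^{\mathbb Z}$ of a regular point $x$ is defined by $T^jx\in a_j(x)$. A function $g$ is \emph{piecewise H\"older} if it is H\"older on each element of $\cA$. We define
\[
Z_n(g):=\sum_{w\in\cA^n}\ \sup_{a_{[0,n)}(x)=w}e^{S_ng(x)},\qquad P_*(g):=\lim_{n\to\infty}\frac1n\log Z_n(g),
\]
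where $S_ng:=\sum_{j<n}g\circ T^j$. Suprema are taken over regular points, and words that do not occur contribute $0$.

\begin{thm}\label{thm map}
Let the horizon be finite and let $g$ be piecewise H\"older with
\begin{equation}\label{eq gap}
P_*(g)>\lim_{n\to\infty}\frac1n\sup S_ng .
\end{equation}
Then the supremum of $h(\nu)+\int g\,d\nu$ over the $T$-invariant probability measures carried by regular points equals $P_*(g)$, and it is attained by exactly one of them. This measure is ergodic, has positive entropy and has full support.
\end{thm}

Condition \eqref{eq gap} follows from $P_*(g)>\sup g$. Thus Theorem \ref{thm map} removes the term $s_0\log2$ and the second inequality from \eqref{eq Carrand}. For $g=0$ it recovers the uniqueness in \cite{CD}. In contrast with \cite{BD,Carrand}, we make no claim about mixing or adaptedness.

We explain why the usual methods do not apply. The transfer operators of \cite{BD,BCD,Carrand} need a quantitative pressure gap, which is not available for large potentials. The criteria of \cite{Bowen,Franco,CT} need expansivity, at least on a set carrying most of the pressure. Here an orbit that barely touches a scatterer can stay close forever to one that barely misses it. Finally, Katok's lemma and the coding of \cite{LM} need adapted measures, and non-adapted measures of positive entropy exist \cite{CDLZ}.

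The proof has three steps. First, continuity of the flow means that a grazing collision folds a curve instead of cutting it. As Blokh \cite{Blokh} and Chung, Rivera-Letelier and Takahasi \cite{CRT} do on the interval, we follow a connected set whose image has a definite size, and we ignore the folds. We show that every such set reaches a fixed periodic orbit in bounded time. This joins arbitrary orbit segments (Proposition \ref{prop glue}). Lemma \ref{lemma follow} adapts an argument of Kato \cite{Kato} for continuum-wise expansive maps.

Second, for segments that are typical for a measure of positive entropy, this construction does not change the itinerary. This is our version of Katok's lemma (Proposition \ref{prop Katok}). The principle that orbits shadowing the singularities carry little entropy goes back to Hofbauer, and was used on surfaces by Buzzi \cite{Buzzi}.

Third, if there were two equilibrium states, we could switch between their typical orbits about once every $L$ collisions. Each switch has a bounded cost, whereas the choice of its position gains $\log L$. This would increase the pressure. A related count shows that equilibrium states of the flow have positive entropy. See \cite{LR} for a one-dimensional counterpart of the latter fact.

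Section \ref{sec prelim} collects known facts and introduces a coding. Section \ref{sec base} constructs the connecting orbits, and Section \ref{sec Katok} proves our version of Katok's lemma. Theorem \ref{thm map} is proved in Section \ref{sec map}. Theorem \ref{thm main} and Corollary \ref{cor main} are proved in Section \ref{sec flow}.

\subsection*{Notation and terminology}
\begin{itemize}
\item Distances in $M$ are measured in the maximum norm of $(r,\varphi)$, and $R(x,\delta)$ is the closed square of radius $\delta$ centered at $x$. We equip $\Omega$ with the quotient metric.
\item We write $a_{[i,j)}(x)$ for the word $a_i(x)\cdots a_{j-1}(x)$, and $[w]$ for the cylinder of a word $w$.
\item We write $\mu(\psi)$ for $\int\psi\,d\mu$.
\item The letter $C$ denotes a constant that may change from line to line.
\end{itemize}

\section{Preliminary}\label{sec prelim}
This section contains the properties of the billiard that we use. The table is fixed from now on. The involution $(r,\varphi)\mapsto(r,-\varphi)$ reverses time. Hence each statement has a mirror image, with stable and unstable exchanged, which we use freely.

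\begin{itemize}
\item[(F1)] There are constant cones $\mathcal C^u$ of positive slopes and $\mathcal C^s$ of negative slopes, bounded away from the axes, such that $DT^n$ preserves $\mathcal C^u$ and expands it by at least $C^{-1}\Lambda^n$, where $\Lambda>1$. An \emph{unstable curve} is an arc tangent to $\mathcal C^u$, possibly a point. It is \emph{admissible} if its curvature is below a suitable constant. Segments are admissible, and so are smooth images of admissible curves. The set $\cS_{-n}\setminus\cS_0$ is a finite union of unstable curves. In particular, only countably many trajectories have two tangencies. See \cite[Chapter 4]{CM} and \cite[Section 2]{BCD}.
\item[(F2)] There is $C_0$, and for each $n\ge1$ there is $\bar\delta(n)>0$, such that an unstable curve of diameter at most $\bar\delta(n)$ is cut by $\cS_n$ into at most $C_0n$ pieces, and a set of diameter at most $\bar\delta(n)$ meets at most $C_0n$ components of $M\setminus\cS_n$. This is Bunimovich's linear complexity bound combined with compactness; see \cite[Section 2]{BCD}.
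\item[(F3)] The maps $T$ and $\tau$ are H\"older on each element of $\cA$, and $\Phi_t$ is H\"older, uniformly for bounded $t$. Indeed, one passage near a scatterer turns an error $\epsilon$ into an error $O(\sqrt\epsilon)$, whether the scatterer is hit or missed.
\item[(F4)] Local stable manifolds are pairwise disjoint stable curves with uniformly Lipschitz tangents, on which every $T^n$, $n\ge1$, is smooth. Let $c>0$ and let $W\subset\{\cos\varphi\ge c\}$ be an admissible unstable curve. The points of $W$ whose stable manifold does not extend a distance $\epsilon$ on both sides form a set of length at most $C\epsilon$, with $C=C(c)$ \cite[Section 5.12]{CM}. By absolute continuity and ergodicity \cite[Chapters 5 and 6]{CM}, almost every point of $W$ has a dense forward orbit.
\item[(F5)] If $W$ and $V$ are nondegenerate admissible unstable and stable curves, then there are $n\ge1$ and an interior point $x\notin\cS_n$ of $W$ such that $T^nx$ is an interior point of $V$. This follows from mixing and \cite[Lemmas 7.87 and 7.90]{CM}; see also \cite[Lemma 3.13]{DK}.
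\end{itemize}

Let $X\subset\cA^{\mathbb Z}$ be the closure of the set of itineraries of regular points. It is a subshift. The next lemma is a form of the known expansivity of $T$ \cite{BD}.

\begin{lemma}\label{lemma coding}
There is a continuous map $\pi:X\to M$ with $\pi(a(x))=x$ for every regular $x$.
\end{lemma}
\begin{proof}
Take two convergent sequences of regular points whose itineraries tend to the same $\omega\in X$. We must show that the limits agree. Lifting to the plane and passing to subsequences, we obtain two polygonal trajectories whose vertices $q_j$ and $q'_j$ lie on the same lifted scatterer. Let $u_j,u_j'$ be the unit directions and $\tau_j,\tau_j'$ the lengths of the sides leaving these vertices. Then $u_j-u_{j-1}=c_j\,\mathbf n(q_j)$, where $c_j\ge0$ and $\mathbf n$ is the outer normal of the scatterer, and likewise for $u'_j$. For $E_j:=\langle u_j-u'_j,q_j-q'_j\rangle$ we compute
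\begin{align*}
E_j-E_{j-1}={}&\tfrac12(\tau_{j-1}+\tau'_{j-1})|u_{j-1}-u'_{j-1}|^2\\
&+c_j\langle \mathbf n(q_j),q_j-q_j'\rangle+c'_j\langle \mathbf n(q'_j),q'_j-q_j\rangle .
\end{align*}
By convexity, all three terms are nonnegative. Since $E_j$ is bounded, $|u_j-u_j'|\to0$ and hence $E_j\to0$ as $j\to\pm\infty$. Thus $E_j\equiv0$ and all three terms vanish. By finite horizon, $c_j>0$ for some $j$, and strict convexity gives $q_j=q_j'$. As $u_i=u_i'$ for all $i$, the polygons coincide.
\end{proof}

Each $\omega\in X$ therefore codes a trajectory. If this trajectory has no tangency, then $\omega=a(\pi(\omega))$. A piecewise H\"older function $g$ extends continuously to $X$, and $P_*(g)$ is the topological pressure of this extension. Since $X$ is a subshift, $g$ has an equilibrium state on $X$ \cite[Chapter 9]{Walters}.

\begin{lemma}\label{lemma measures}
An ergodic measure $\nu$ on $X$ is either carried by itineraries of regular points, or has zero entropy and is carried by the codes of one periodic trajectory.
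\end{lemma}
\begin{proof}
If the first alternative fails, then by ergodicity and recurrence almost every coded trajectory has infinitely many tangencies. By (F1), $\pi_*\nu$ is atomic. By recurrence and ergodicity again, it is carried by the finitely many collisions of one periodic trajectory. If $\pi(\omega)=z$, then $\omega_{[0,n)}$ is the word of regular points arbitrarily close to $z$. By (F2), there are at most $C_0n$ such words, so $h(\nu)=0$.
\end{proof}

In the first case we identify $\nu$ with a $T$-invariant measure. In both cases, suspending $\nu$ with the roof $\tau$ gives an ergodic measure $\mu$ of the flow. Every ergodic measure of the flow arises in this way. Indeed, it is carried either by regular trajectories or by a periodic one, and the codes of a periodic trajectory form a nonempty compact invariant set. For a H\"older potential $\psi$, the function
\[
g_\psi(x):=\int_0^{\tau(x)}\bigl(\psi(\Phi_tx)-P(\psi)\bigr)\,dt
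\]
is piecewise H\"older. Abramov's formula gives
\begin{equation}\label{eq Abramov}
h(\nu)+\nu(g_\psi)=\nu(\tau)\bigl(h(\mu)+\mu(\psi)-P(\psi)\bigr),\qquad h(\nu)=\nu(\tau)h(\mu).
\end{equation}
Hence $P_*(g_\psi)=0$, and $\nu$ is an equilibrium state of $g_\psi$ if and only if $\mu$ is an equilibrium state of $\psi$.

\section{Connecting orbit segments through a common base}\label{sec base}
The aim of this section is Proposition \ref{prop glue}. We observe trajectories only at collisions that are far from grazing, so that the dynamics becomes continuous.

By finite horizon and compactness, there are $c_0\in(0,1/2)$ and $L_0$ such that every trajectory visits
\[
M_*:=\{\cos\varphi\ge c_0\}
\]
with time gaps at most $L_0$. A \emph{frame} is a sequence $\mathbf x=(x_j)$ of collisions of one trajectory with
\[
\cos\varphi(x_j)\ge c_0/2,\qquad x_{j+1}=\Phi_{t_j}x_j,\qquad 0<t_j\le L_0+1 .
\]
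It is \emph{canonical} if it consists of consecutive visits to $M_*$. Every frame can be prolonged by visits to $M_*$.

The flow is continuous and is uniformly transverse to $M$ at the points of a frame. Hence there is $\delta_0\in(0,c_0/4)$ with the following property. For every step of every frame, $t_j$ extends to a continuous function on $R(x_j,\delta_0)$ with $\Phi_{t_j(y)}y\in M$, and the same holds in backward time. We call $y\mapsto\Phi_{t_j(y)}y$ the \emph{holonomy}. The holonomies, their inverses and the functions $t_j$ are uniformly H\"older. Where the step has no tangency, the holonomy is locally $T^m$ with $1\le m\le m_0$, for a constant $m_0$.

For $y$ near $x_0$, let $y_j$ be its successive images under the holonomies. For a set $U$ we define $U_j$ in the same way. For $a\le0\le b$ and $\delta\le\delta_0$, we set
\[
B_{[a,b]}(\mathbf x,\delta):=\{y: y_j\in R(x_j,\delta)\text{ for }a\le j\le b\}.
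\]
If $\mathbf x$ is canonical, $\delta$ is small and $y\in B_{[a,b]}(\mathbf x,\delta)$, then $(y_j)$ is a frame with the same holonomies. We call it a \emph{shadow} of $\mathbf x$.

\subsection{Auxiliary lemmas}
\begin{lemma}\label{lemma count}
For each $\epsilon>0$ there are $\delta_\epsilon\in(0,\delta_0)$ and $C$ with the following property. For every frame $\mathbf x$, every $\delta\le\delta_\epsilon$ and every admissible unstable curve $W\subset R(x_0,\delta)$, the set $W\cap B_{[0,k]}(\mathbf x,\delta)$ is a union of at most $Ce^{\epsilon k}$ arcs $W'$. Each $W'_k$ is an admissible unstable curve, and each $W'$ has length at most $C\Lambda^{-k}$.
\end{lemma}
\begin{proof}
Choose $l$ with $C_0m_0l\le e^{\epsilon l}$, and take $2\delta_\epsilon\le\bar\delta(m_0l)$. By (F2), an unstable curve in $R(x_j,\delta)$ splits into at most $e^{\epsilon l}$ closed arcs, on the interior of each of which the next $l$ holonomies are smooth. The images of such an arc are increasing curves, and an increasing curve meets a square in a connected set. So the next $l$ constraints leave at most one subarc of each arc. We repeat this every $l$ steps. The bound on the length follows from (F1).
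\end{proof}

We fix $\epsilon_1:=(\log\Lambda)/20$. For a sufficiently large constant $C_1$, we set
\[
N_k:=C_1e^{\epsilon_1k},\qquad \rho_k:=C_1e^{\epsilon_1k}\Lambda^{-k}.
\]
We choose $\delta_1>0$ so small that $\delta_1$-shadows are frames, and that there is a parallelogram $\Pi$ with both side directions in $\mathcal C^u$ such that
\[
R(0,2\delta_1)\subset\operatorname{Int}\Pi\subset\Pi\subset\operatorname{Int}R(0,\delta_{\epsilon_1}).
\]

\begin{lemma}\label{lemma thin}
For every frame $\mathbf x$, the set $B_{[-k,0]}(\mathbf x,2\delta_1)$ lies in the $\rho_k$-neighborhood of at most $N_k$ admissible unstable curves contained in $R(x_0,\delta_0)$. Moreover, there are constants $A>0$ and $\lambda>1$ such that every connected set $U\subset B_{[a,b]}(\mathbf x,2\delta_1)$ satisfies
\begin{equation}\label{eq cw}
\diam U_j\le A\lambda^{-\min\{j-a,\,b-j\}}\qquad(a\le j\le b).
\end{equation}
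\end{lemma}
\begin{proof}
Put $\delta:=\delta_{\epsilon_1}$ and let $z\in B_{[-k,0]}(\mathbf x,2\delta_1)$. Draw a ray from $z$ in a stable direction, and let $V$ be its maximal initial segment in $B_{[-k,0]}(\mathbf x,\delta)$. By the mirror image of Lemma \ref{lemma count}, $V$ has length at most $\rho_k$. By maximality, $V_{-j}$ reaches $\partial R(x_{-j},\delta)$ for some $0\le j\le k$. Since $V_{-j}$ is connected, it meets $x_{-j}+\partial\Pi$.

Thus $V$ meets the image at index $0$ of the part of $x_{-j}+\partial\Pi$ that stays $\delta$-close to the frame up to that index. By Lemma \ref{lemma count}, this image consists of at most $4Ce^{\epsilon_1j}$ admissible unstable curves. Summing over $j$ proves the first claim.

The $\rho_k$-neighborhoods of a stable curve and of an unstable curve meet in a set of diameter at most $C\rho_k$. By the first claim and its mirror image, $B_{[-k,k]}(\mathbf x,2\delta_1)$ is covered by $N_k^2$ such sets. Projecting to the axes, we see that a connected subset has diameter at most $CN_k^2\rho_k$. This decays exponentially in $k$, and \eqref{eq cw} follows.
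\end{proof}

A path $U\subset M$ is called \emph{$(\eta,k)$-unstable} if $\diam U\ge\eta$ and $U\subset B_{[-k,0]}(\mathbf x,\delta_1)$ for some canonical frame $\mathbf x$. We define \emph{$(\eta,k)$-stable} paths using $B_{[0,k]}$. Such paths may have arbitrarily many folds.

\begin{lemma}\label{lemma follow}
For each $\delta\in(0,\delta_1]$ there is $\eta(\delta)\in(0,\delta]$ such that the following hold.
\begin{itemize}
\item[(a)] For every canonical frame $\mathbf x$ and every $n$, each of $B_{[0,n]}(\mathbf x,\delta)$ and $B_{[-n,0]}(\mathbf x,\delta)$ contains a path through $x_0$ of diameter at least $\eta(\delta)$.
\item[(b)] For each $\eta>0$ there is $k=k(\eta,\delta)$ with the following property. Let $U$ be an $(\eta,k)$-unstable path, and let $\mathbf z=(z_j)_{0\le j\le n}$ be a frame with $z_0\in U$ and $n\ge k$. Then $U$ has a subpath $U'\subset B_{[0,n]}(\mathbf z,\delta)$ through $z_0$ with $\diam U'_n\ge\eta(\delta)$.
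\end{itemize}
\end{lemma}
\begin{proof}
Choose $k_\delta$ with $A\lambda^{-k_\delta}<\delta$. By uniform continuity of the holonomies, there is $\eta(\delta)$ such that a set of diameter at least $\delta$ at some index has diameter at least $\eta(\delta)$ at all indices within $k_\delta$ of it.

(a) Prolong $\mathbf x$ to an index $n'\ge n$ with $\rho_{n'}<\eta(\delta)$. Draw a stable ray from $x_{n'}$. Take its maximal initial segment whose preimages stay $\delta$-close to the frame down to index $0$. This segment has length at most $\rho_{n'}$, and its preimage at some index $j$ has diameter at least $\delta$. By \eqref{eq cw}, $j<k_\delta$ or $n'-j<k_\delta$. The second case is excluded by the choice of $n'$. Hence the preimage at index $0$ is the required path. The other statement is the mirror image.

(b) Take $k\ge k_\delta$ with $A\lambda^{-k}<\eta$. Extend $\mathbf z$ backward by the shadow through $z_0$ of the frame that comes with $U$. Then $U\subset B_{[-k,0]}(\mathbf z,2\delta_1)$. By \eqref{eq cw}, $U$ is not contained in $B_{[0,n]}(\mathbf z,\delta)$. Move along $U$ from $z_0$ up to the first exit from this set. This gives a subpath $U'$ with $\diam U'_j\ge\delta$ for some $0\le j\le n$. Applying \eqref{eq cw} on $[-k,n]$ gives $n-j<k_\delta$, and hence $\diam U'_n\ge\eta(\delta)$.
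\end{proof}

\subsection{Construction of connecting orbits}
We first show that a folded path cannot avoid the genuine stable manifolds.

\begin{lemma}\label{lemma barrier}
For each $\eta>0$ there are $k$ and finitely many local stable manifolds, each containing a point with dense forward orbit, such that every $(\eta,k)$-unstable path meets one of them.
\end{lemma}
\begin{proof}
Put $N:=N_k$, $\rho:=\rho_k$ and $\ell:=\sqrt\rho$. Since $N\ell\to0$, we may take $k$ so large that $N\ell$ is as small as needed below. The compact subsets of $M$ form a totally bounded space in the Hausdorff metric. It therefore suffices to fix an $(\eta,k)$-unstable path $U^0$, and to find two stable manifolds such that every $(\eta,k)$-unstable path $U$ within Hausdorff distance $\rho$ of $U^0$ meets one of them.

Let $\gamma_i$ be the at most $N$ curves that Lemma \ref{lemma thin} provides for $U^0$. Let $G_i\subset\gamma_i$ be the set of points with dense forward orbit whose stable manifold extends a vertical distance $2\ell$ on both sides. By (F4), $\gamma_i\setminus G_i$ has length at most $C\ell$.

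Let $b$ be a large constant depending only on the cones. We call $y\in\gamma_i$ \emph{flanked} if, on each side of $y$, there is a point of $G_i$ at arclength distance between $b\rho$ and $2b\rho$. A maximal disjoint family of subarcs of length $b\rho$ missing $G_i$ has at most $C\ell/(b\rho)$ members. Every point that is not flanked lies within $4b\rho$ of one of these subarcs or of an end of $\gamma_i$. Hence the $\rho$-neighborhood of all non-flanked points is covered by squares whose diameters sum to at most $CN\ell<\eta$. Since $U^0$ is connected, it passes within $\rho$ of a flanked point $y$. So $U$ contains a point $z$ within $2\rho$ of $y$.

The stable manifolds $W^\pm$ of the two points flanking $y$ are graphs $r=f^\pm(s)$ over $|s|\le\ell$, where $s:=\varphi-\varphi(y)$. They are distinct, because a stable curve meets $\gamma_i$ only once. If $b$ is large, $z$ lies in the strip $\Sigma$ between them. The function $f:=f^+-f^-$ is positive, satisfies $f(0)\le C\rho$, and has a uniformly Lipschitz derivative. Therefore
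\[
f(s)\le f(s)+f(-s)\le 2f(0)+Cs^2\le C\rho\qquad(|s|\le\ell).
\]
So $\Sigma$ lies within $C\rho$ of a stable curve. It thus meets the $2\rho$-neighborhood of each $\gamma_j$ in a set of diameter at most $C\rho$. It follows that the projection of $U\cap\Sigma$ to the $\varphi$-axis has length at most $CN\rho<\ell/2$. A subpath of $U$ that starts at $z$ and stays in $\Sigma$ therefore cannot reach the top or the bottom of $\Sigma$. Since $\diam\Sigma\le C\ell<\eta$, the path $U$ leaves $\Sigma$. Hence it meets $W^+$ or $W^-$.
\end{proof}

We now fix the base. A shortest segment joining two distinct lifted scatterers gives a hyperbolic orbit $\{p,Tp\}$ of period two with $\varphi=0$. Choose $\delta_p\le\delta_1$ so small that the $2\delta_p$-neighborhood of this orbit lies in $M_*$, and that $T$ is smooth there and the local stable manifold theorem applies. Put $\eta_p:=\eta(\delta_p)$. Let $W^u_\pm$ and $W^s_\pm$ be the arcs of diameter $\eta_p/4$ issuing from $p$ in $W^u_{\rm loc}(p)$ and $W^s_{\rm loc}(p)$.

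\begin{lemma}\label{lemma connect}
For each $\eta>0$ there are $k$ and $D$ such that, for every $(\eta,k)$-unstable path $U$ and every $(\eta,k)$-stable path $V$, we have $\Phi_tz\in V$ for some $z\in U$ and some $t\in(0,D]$.
\end{lemma}
\begin{proof}
Take $k\ge k(\eta,\delta_p)$ for which Lemma \ref{lemma barrier} holds, with stable manifolds $W_i$. Fix a small $\theta\in(0,\delta_p)$ and a large $m\ge k$. The images of $W_i$ shrink toward a dense orbit. So there is $n_i$ such that $T^{n_i+j}W_i$ lies within $\theta$ of $T^jp$ for $0\le j\le2m$.

Let $z\in U\cap W_i$. Apply Lemma \ref{lemma follow}(b), with $\delta=\delta_p$, to the frame formed by $z$ and its visits to $M_*$ up to $T^{n_i+2m}z$. We obtain a subpath of $U$ which is carried, in a time bounded independently of $U$, onto a path $U^*$. The path $U^*$ has diameter at least $\eta_p$ and passes within $\theta$ of $p$. Its last $2m$ preimages stay within $2\delta_p$ of the orbit of $p$. If $m$ is large in terms of $\theta$, then $U^*$ lies within $\theta$ of $W^u_{\rm loc}(p)$. So it runs along $W^u_+$ or $W^u_-$ from end to end, up to an error $C\theta$. In the same way, a subpath of $V$ is carried backward onto a path $V^*$ running along $W^s_+$ or $W^s_-$.

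By (F5), for each of the four pairs of arcs, a smooth piece of some $T^nW^u_\pm$ crosses $W^s_\pm$ transversally at an interior point. Fix a small parallelogram around each of these four points, such that the first curve joins one pair of opposite sides and the second curve joins the other pair. If $\theta$ is small, subpaths of $T^nU^*$ and $V^*$ do the same. Hence they intersect.
\end{proof}

For a canonical frame $\mathbf x=(x_j)_{0\le j\le n}$, let $Y(\mathbf x,\delta)$ be the connected component containing $x_0$ of the open set of points $y$ with $d(y_j,x_j)<\delta$ for $0\le j\le n$.

\begin{prop}\label{prop glue}
For each $\delta\in(0,\delta_1]$ there is $D$ with the following property. Let $\mathbf x^i=(x^i_j)_{0\le j\le n_i}$, $1\le i\le m$, be canonical frames. Then there is a regular trajectory passing through points $y^i\in Y(\mathbf x^i,\delta)$ such that, for each $i<m$, the time from $y^i_{n_i}$ to $y^{i+1}$ belongs to $(0,D]$.
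\end{prop}
\begin{proof}
Put $\delta':=\delta/3$ and $\eta:=\eta(\delta')$. Take $k\ge k(\eta,\delta')$ for which Lemma \ref{lemma connect} holds. Prolonging each frame by $k$ steps only changes $D$, so we may assume $n_i\ge k$.

We construct paths $U^i\subset Y(\mathbf x^i,\delta)$ such that $U^i_{n_i}$ is $(\eta,k)$-unstable. Let $U$ be the path $U^{i-1}_{n_{i-1}}$. For $i=1$, let $U$ be any $(\eta,k)$-unstable path; one exists by Lemma \ref{lemma follow}(a). The same lemma gives an $(\eta,k)$-stable path $V\subset B_{[0,n_i]}(\mathbf x^i,\delta')$ through $x^i_0$. By Lemma \ref{lemma connect}, some $z\in U$ flows in bounded time to a point $x'\in V$.

Consider the frame formed by $z$, its visits to $M_*$ before $x'$, and the shadow $(x'_j)_{0\le j\le n_i}$ of $\mathbf x^i$. Apply Lemma \ref{lemma follow}(b) to it with radius $\delta'$, and let $U^i$ be the image at $x'$ of the resulting subpath of $U$. Then $U^i\cup V$ is a connected subset of $B_{[0,n_i]}(\mathbf x^i,2\delta')$ containing $x_0^i$. Hence $U^i\subset Y(\mathbf x^i,\delta)$. Moreover, $U^i_{n_i}$ is $(\eta,k)$-unstable, and $U^i$ is reached from $U$ in a bounded number of steps. This completes the induction.

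The trajectory of any point of $U^m$ passes through all the $U^i$, with bounded transition times. The sets $Y(\mathbf x^i,\delta)$ are open, the holonomies are continuous, and regular points are dense. So a small perturbation makes the trajectory regular.
\end{proof}

\section{A version of Katok's lemma for measures that need not be adapted}\label{sec Katok}
Here we show that Proposition \ref{prop glue} preserves the itineraries of typical segments. By Lemma \ref{lemma measures}, every ergodic measure of positive entropy on $X$ may be regarded as a $T$-invariant measure.

\begin{lemma}\label{lemma components}
For each $\epsilon>0$ there is $C$ such that, for every unstable curve $W$ and every $w\in\cA^k$, the set of points of $W\setminus\cS_k$ with word $w$ has at most $Ce^{\epsilon k}$ components.
\end{lemma}
\begin{proof}
Choose $l$ with $C_0l\le e^{\epsilon l}$. By Lemma \ref{lemma coding} and the density of regular points, there is $l'$ such that, for $l'\le j<k-l'$, the image under $T^j$ of all points with word $w$ lies in one square $R_j$ of diameter $\bar\delta(l)$. We cut the images of $W$ at the singularities, and intersect them with $R_j$ every $l$ steps. As in Lemma \ref{lemma count}, each block of $l$ steps multiplies the number of arcs by at most $e^{\epsilon l}$. The first $l'$ steps and the last $l+l'$ steps contribute a constant factor. Each component in question is one of the resulting arcs.
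\end{proof}

We say that $(u,w)\in\cA^k\times\cA^k$ is \emph{linked} if there is $z\in\cS_0$ with $T^iz\notin\cS_0$ for $0<|i|\le k+1$, such that the symbols of $T^{-k-1}z,\dots,T^{-2}z$ spell $u$ and those of $Tz,\dots,T^kz$ spell $w$.

\begin{lemma}\label{lemma linked}
Let $\nu$ be ergodic with $h:=h(\nu)>0$. For $\nu$-almost every $x$ there is $k_0$ such that, for all $k\ge k_0$ and $e\in\{1,2\}$, neither of the pairs
\[
\bigl(a_{[0,k)}(x),\,a_{[k+e,2k+e)}(x)\bigr),\qquad \bigl(a_{[-2k-e,-k-e)}(x),\,a_{[-k,0)}(x)\bigr)
\]
is linked.
\end{lemma}
\begin{proof}
Let $\epsilon:=h/5$. Let $\mathcal T_k$ be the set of words of length $k$ in which the blocks of a large fixed length have frequencies close to those of $\nu$. With suitable choices, the standard count of words with given frequencies gives $\#\mathcal T_k\le e^{(h+\epsilon)k}$ for large $k$. By the ergodic theorem, for almost every $x$ the four words in the statement belong to $\mathcal T_k$ for all large $k$.

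For $w\in\cA^k$, let $I^+_w$ be the set of $z\in\cS_0$ that satisfy the conditions on the future in the definition of a linked pair. Define $I^-_u$ using the past. The sets $I_w^+$ are open in $\cS_0$ and pairwise disjoint. By (F1) and Lemma \ref{lemma components}, each of them consists of at most $Ce^{\epsilon k}$ arcs. The same holds for the sets $I_u^-$.

A pair $(u,w)$ is linked exactly when $I_u^-\cap I_w^+\neq\emptyset$. Two families of disjoint open arcs in $\cS_0$, with $N$ and $N'$ members, have at most $2(N+N')$ intersecting pairs, since each intersection begins at an endpoint of one of the arcs. Therefore $\mathcal T_k\times\mathcal T_k$ contains at most $Ce^{(h+2\epsilon)k}$ linked pairs.

The words of length $2k+e$ built from these pairs whose cylinders have measure at most $e^{-2(h-\epsilon)k}$ thus have total measure at most $Ce^{-hk/5}$. The claim follows from the Borel--Cantelli lemma and the Shannon--McMillan--Breiman theorem, applied forward and backward.
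\end{proof}

\begin{prop}\label{prop Katok}
Let $\nu_1,\nu_2$ be ergodic measures of positive entropy, and let $g$ be piecewise H\"older. There are compact sets $K_1,K_2$ of regular points with $\nu_i(K_i)>0$, and an integer $D$, with the following property. Suppose that $x^i$ and $T^{n_i}x^i$ belong to $K_1\cup K_2$ for $1\le i\le m$, and put $w_i:=a_{[0,n_i)}(x^i)$. Then there are words $c_i$ of length at most $D$ and a regular point $z$ such that
\[
a_{[0,n)}(z)=w_1c_1w_2\cdots c_{m-1}w_m,\qquad S_ng(z)\ge\sum_{i=1}^mS_{n_i}g(x^i)-Dm,
\]
where $n$ is the length of the concatenation.
\end{prop}
\begin{proof}
Since every orbit visits $M_*$, we have $\nu_i(M_*)>0$. Choose compact sets $K_i\subset M_*$ of regular points, of positive measure, on which Lemma \ref{lemma linked} holds with a common $k_0$. Choose $\delta\le\delta_1$ so small that the $\delta$-neighborhood of $K:=K_1\cup K_2$ avoids $\cS_{k_0+3}\cup\cS_{-k_0-3}$.

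Suppose that $x,T^nx\in K$. Let $\mathbf x$ be the canonical frame from $x$ to $T^nx$, and put $w:=a_{[0,n)}(x)$. Each $y\in Y(\mathbf x,\delta)$ determines an arc of trajectory from $y$ to its last image along the frame. Let $Y'$ be obtained from $Y(\mathbf x,\delta)$ by removing the countably many points whose trajectories have two tangencies. This set is still connected. Let $Y''\subset Y'$ consist of the points whose arc has no tangency and has word $w$. Then $Y''$ is open in $Y'$ and contains $x$. We claim that $Y''=Y'$.

If not, some $y\in Y'\setminus Y''$ lies in the closure of $Y''$. Its arc has a tangency, since otherwise the word would be constant near $y$. This is the only tangency of its trajectory. Let $u$ be the word of the arc before the flight into the tangency, and $u'$ the word after the flight out of it. Nearby points of $Y''$ either hit or miss the scatterer at that place. Hence $w=uvu'$, where $v$ has length $1$ or $2$.

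By the choice of $\delta$, we have $k:=\min\{|u|,|u'|\}\ge k_0$. The last $k$ symbols of $u$ and the first $k$ symbols of $u'$ form a linked pair. This contradicts Lemma \ref{lemma linked} at $x$ if $k=|u|$, and at $T^nx$ if $k=|u'|$. The claim is proved.

Thus every regular $y\in Y(\mathbf x,\delta)$ has word $w$. By \eqref{eq cw}, the distance $d(y_j,x_j)$ is exponentially small in the distance from $j$ to the ends of the frame. Each step contains at most $m_0$ collisions, and these have the same symbols for $x$ and $y$. So (F3) gives $|S_ng(y)-S_ng(x)|\le C$. We now apply Proposition \ref{prop glue} to the canonical frames of the given segments. Each transition has boundedly many collisions and $g$ is bounded, which completes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm map}}\label{sec map}
Both main theorems rest on the following statement, which does not require \eqref{eq gap}.

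\begin{prop}\label{prop unique}
A piecewise H\"older function $g$ has at most one ergodic equilibrium state of positive entropy on $X$. Such a measure has full support in $X$.
\end{prop}
\begin{proof}
We normalize $P_*(g)=0$. Suppose that $\nu_1\ne\nu_2$ are two such measures, and take $K_1,K_2$ and $D$ from Proposition \ref{prop Katok}. There are a word $v$ and a number $f$ with $\nu_1[v]>f>\nu_2[v]$. By the ergodic theorem we may shrink the sets $K_i$, keeping their measures positive, so that for some integer $\ell_0$ the following holds:
\begin{itemize}
\item[$(*)$] for $\ell\ge\ell_0$, each of the words $a_{[0,\ell)}(x)$ and $a_{[-\ell,0)}(x)$ contains more than $f\ell$ occurrences of $v$ if $x\in K_1$, and fewer than $f\ell$ if $x\in K_2$.
\end{itemize}
Put $\kappa:=\min_i\nu_i(K_i)$ and $\kappa':=\kappa^4/2$. By the mean ergodic theorem for $\nu_1\times\nu_2$, there are arbitrarily large $N$ with $\nu_i(K_i\cap T^{-N}K_i)\ge\kappa'$ for both $i$. Let $L\ge D$ be a large multiple of $4$. Below, $L$ is fixed and $N\to\infty$ along these values.

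\emph{Step 1: typical words.} Put $m:=\lfloor N/(2L)\rfloor-1$, and consider the $2m$ windows $[jL,jL+L/4)$, $1\le j\le2m$. For $\nu_i$, we call a window \emph{rich} for $x$ if it contains at least $\kappa L/8$ times $s$ with $T^sx\in K_i$. If $L$ is large, each window is rich with probability at least $1-\kappa'/8$. By Markov's inequality, at least $m$ windows are rich outside a set of measure $\kappa'/4$.

Since $h(\nu_i)+\nu_i(g)=0$, the theorems of Birkhoff and Shannon--McMillan--Breiman give
\[
e^{S_Ng(x)}\ge e^{-o(N)}\nu_i[a_{[0,N)}(x)]
\]
outside another set of measure $\kappa'/4$. There are at most $4^m$ ways to select $m$ windows. Hence we find $m$ selected windows and a finite set $E_i\subset K_i\cap T^{-N}K_i$ with the following properties. The points of $E_i$ have distinct words of length $N$, all the selected windows are rich for each of them, and
\begin{equation}\label{eq weight}
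\sum_{x\in E_i}e^{S_Ng(x)}\ge4^{-m}e^{-o(N)} .
\end{equation}

\emph{Step 2: interleaving.} A \emph{datum} consists of $x\in E_1$, $y\in E_2$, times $s_1<\dots<s_m$ at which $x$ visits $K_1$, and times $t_1<\dots<t_m$ at which $y$ visits $K_2$, with one time in each of the respective selected windows. Put $s_0=t_0=0$ and $s_{m+1}=t_{m+1}=N$. We apply Proposition \ref{prop Katok} to the $2m+2$ segments
\[
a_{[s_0,s_1)}(x),\ a_{[t_0,t_1)}(y),\ \dots,\ a_{[s_m,s_{m+1})}(x),\ a_{[t_m,t_{m+1})}(y),
\]
each of which is longer than $3L/4$. This assigns a point $z$ to each datum.

At the cost of a factor $(D+1)^{2m+1}$, we keep only the data with one fixed sequence of lengths of the connecting words. They all have the same total length $n\in[2N,3N]$. By \eqref{eq weight},
\begin{equation}\label{eq data}
\sum_{\text{data}}e^{S_ng(z)}\ge \frac{16^{-m}e^{-o(N)}(\kappa L/8)^{2m}e^{-D(2m+2)}}{(D+1)^{2m+1}} .
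\end{equation}

\emph{Step 3: multiplicity.} Suppose that two data give the same word $a_{[0,n)}(z)$. Let $J\le J'$ be the positions at which their $i$-th connecting words begin. Up to a fixed constant, each position is of the form $s_j+t_{j-1}$ or $s_j+t_j$. So $J'-J<L/2$.

Suppose that $J'-J\ge D+\ell_0$. Consider the block that runs from the end of the first connecting word to $J'$. Its length lies in $[\ell_0,L/2)$. It is an initial block of segment $i+1$ for one datum, and a final block of segment $i$ for the other. One of these segments has its ends in $K_1$, and the other has its ends in $K_2$. This contradicts $(*)$.

Hence $J'-J<D+\ell_0$. The word and the positions of all the connecting words determine the $s_j$ and $t_j$, and then $x$ and $y$. So each word comes from at most $(2D+2\ell_0)^{2m+1}$ data. With \eqref{eq data}, this gives
\[
Z_n(g)\ge e^{-o(N)}(L/C)^{2m},
\]
where $C$ does not depend on $L$. If $L\ge eC$, we obtain $P_*(g)\ge1/(3L)>0$. This contradiction proves uniqueness.

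\emph{Step 4: support.} Let $\nu_1$ be the equilibrium state, and suppose that $\nu_1[v]=0$ for a word $v$ of $X$. Apply Proposition \ref{prop Katok} with $\nu_2$ equal to the smooth invariant measure, which is ergodic and has positive entropy and full support. Fix an orbit segment from $K_2$ to $K_2$ whose word contains $v$.

We construct $E_1$ as in Step 1, using only points whose itineraries avoid $v$. We cut $x\in E_1$ at the times $s_j$ and insert the fixed segment at each cut. In the resulting word, $v$ occurs at every insertion, and it occurs only within a bounded distance of the insertions. For fixed lengths of the connecting words, the resulting word therefore determines each $s_j$ up to a bounded error. As before, $Z_n(g)\ge e^{-o(N)}(L/C)^m$ for some $n\in[N,2N]$, which is impossible for large $L$.
\end{proof}

\emph{Proof of Theorem \ref{thm map}.}
Every invariant measure $\nu$ on $X$ satisfies $\nu(g)\le\lim\frac1n\sup S_ng$. By \eqref{eq gap}, every equilibrium state on $X$ thus has positive entropy. Equilibrium states exist, and their ergodic components are equilibrium states. So Proposition \ref{prop unique} shows that there is exactly one, and that it is ergodic. By Lemma \ref{lemma measures}, it is carried by regular points. It has full support in $M$, because $\pi$ is continuous and onto. Finally, every $T$-invariant measure carried by regular points is isomorphic to a measure on $X$.
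\qed

\section{Proofs of Theorem \ref{thm main} and Corollary \ref{cor main}}\label{sec flow}
It remains to exclude equilibrium states of zero entropy for the flow. We fix a H\"older potential $\psi$ and set $A_t(x):=\int_0^t\psi(\Phi_sx)\,ds$. By dominated convergence, $A_t$ is continuous on $\Omega$. The continuous potential $A_1$ has the same averages as $\psi$, and its Birkhoff integrals differ from $A_t$ by a bounded amount. So the variational principle computes $P(\psi)$ from separated sets with the weights $e^{A_t}$.

\begin{lemma}\label{lemma flow glue}
For each $\delta>0$ there is $D$ with the following property. For all $x^1,\dots,x^m\in\Omega$ and $t_1,\dots,t_m\ge0$, there are $z\in\Omega$ and times $s_i$ with $s_1=0$ and $0\le s_{i+1}-s_i-t_i\le D$ such that
\[
\max_{0\le t\le t_i}d(\Phi_{s_i+t}z,\Phi_tx^i)\le\delta,\qquad |A_{t_i}(\Phi_{s_i}z)-A_{t_i}(x^i)|\le D .
\]
\end{lemma}
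\begin{proof}
Enclose each segment in a canonical frame that overshoots it by a time between $1$ and $L_0+1$ at both ends. Apply Proposition \ref{prop glue} with a small radius $\delta'$. Along a frame with $n$ steps, \eqref{eq cw} gives
\[
d_j:=d(y_j,x_j)\le\min\{\delta',A\lambda^{-\min\{j,n-j\}}\}.
\]
For each $\beta>0$, the sum $\sum_jd_j^\beta$ therefore tends to $0$ with $\delta'$, uniformly in the frame. By (F3), such a sum controls the accumulated time lag. This proves the first estimate.

During the $j$-th step, the two positions trace unit speed polygons with boundedly many vertices, which stay within $Cd_j^\beta$ of each other. On an interval where both velocities are constant, the integral of the norm of their difference is thus at most $Cd_j^\beta$. So the integrals of $\psi$ over this step differ by at most $Cd_j^{\beta'}$, for some $\beta'>0$. Summing over $j$ proves the second estimate.
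\end{proof}

\begin{prop}\label{prop positive}
Every ergodic equilibrium state of $\psi$ has positive entropy.
\end{prop}
\begin{proof}
We normalize $P(\psi)=0$. Suppose that $\mu$ is ergodic with $h(\mu)=\mu(\psi)=0$.

We first show that $\supp\mu\ne\Omega$. There is $C_2>0$ with $A_t\le C_2$ for all $t\ge0$. Otherwise, repeating a segment with a large integral by means of Lemma \ref{lemma flow glue} would produce an invariant measure with a positive average, contrary to $P(\psi)=0$. The Liouville measure has positive entropy, so its average is negative. Hence the open set $G:=\{A_t<-C_2-1\}$ is nonempty for some $t$.

If $\mu(G)>0$, a typical orbit contains, with positive frequency, disjoint time intervals of length $t$ that start in $G$. Each of them, together with the gap that follows it, contributes at most $-1$ to the integral. This gives $\mu(\psi)<0$. Thus $\mu(G)=0$.

Fix $y\in G$ and $\delta>0$ with $d(y,\supp\mu)>4\delta$. Let $D$ be given by Lemma \ref{lemma flow glue}, put $L:=6D+3$, and let $J$ be a large integer. Since $\mu(A_{jL})=0$, for each $1\le j\le J$ there is $x^j\in\supp\mu$ with $A_{jL}(x^j)\ge0$. For $(j_1,\dots,j_m)\in\{1,\dots,J\}^m$, we glue the segments
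\[
(y,0),\ (x^{j_1},j_1L),\ (y,0),\ \dots,\ (x^{j_m},j_mL),\ (y,0).
\]
We call the times $s_i$ corresponding to $y$ \emph{markers}. At a marker, the orbit is farther than $3\delta$ from $\supp\mu$. On the long segments, it is within $\delta$ of $\supp\mu$.

For some integer $t\in[mL,\,m(JL+2D)+1]$, at least $J^m/(m(JL+2D)+1)$ of these sequences have total duration in $[t-1,t]$. Suppose that two of the corresponding orbits stay $\delta$-close on $[0,t]$. Then no marker of one falls in a long segment of the other. So their markers match in order, up to an error $2D+1$. Comparing consecutive markers gives $|j_i-j'_i|L\le6D+2$, and hence the two sequences are equal.

We have thus obtained a $(t,\delta)$-separated set. Each of its points satisfies $A_t\ge-Cm$, where $C$ does not depend on $J$. Taking $\log J>C+1$ and letting $m\to\infty$, we get $P(\psi)\ge1/(JL+2D)>0$. This is a contradiction.
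\end{proof}

\emph{Proof of Theorem \ref{thm main}.}
By \eqref{eq Abramov}, the ergodic equilibrium states of $\psi$ are exactly the suspensions of those of $g_\psi$ on $X$. In particular, they exist. By Proposition \ref{prop positive} they have positive entropy, so by Proposition \ref{prop unique} there is only one. The ergodic decomposition then gives uniqueness among all invariant measures. Full support follows from Proposition \ref{prop unique} and Lemma \ref{lemma coding}.
\qed

\medskip
\emph{Proof of Corollary \ref{cor main}.}
Let $\mu_q$ be the equilibrium state of $\psi_0+q\psi$. It is the suspension of the unique equilibrium state $\nu_q$ of $g_{\psi_0+q\psi}$ on $X$. These potentials depend continuously on $q$ in the uniform norm, and entropy is upper semicontinuous on $X$. By uniqueness, $\nu_q$ is continuous in $q$, and hence so is $\mu_q(\psi)$. This number is a subgradient at $q$ of the convex function $q\mapsto P(\psi_0+q\psi)$, which is therefore $C^1$.

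Now let $\psi_0=0$. Since entropy is bounded, $\mu_q(\psi)$ tends to the extreme averages of $\psi$ as $q\to\pm\infty$. So $\mu_q(\psi)=\alpha$ for some $q$. If $\mu(\psi)=\alpha$, then $h(\mu)\le P(q'\psi)-q'\alpha$ for every $q'$. For $q'=q$, equality holds if and only if $\mu=\mu_q$. This proves the remaining claims.
\qed

\end{document}
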